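# Wave operators and dispersive estimates for electromagnetic Schrödinger operators of critical decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-i\nabla+A)^2+V$ on $\mathbb R^d$, $d\ge2$, with $A=O(|x|^{-1})$ and $V=O(|x|^{-2})$ in the symbol sense. The potentials may be large and singular at the origin, and need not be homogeneous or symmetric. Under conditions on zero energy alone, we prove that the Møller wave operators are bounded on $L^p$ and that $e^{-itH}$ satisfies the free $L^1\to L^\infty$ estimate. For subcritical scale-invariant potentials we find the sharp range of $p\in(1,\infty)$ in every dimension. For smooth short-range magnetic potentials we obtain both results in every dimension $d\ge3$. The proofs represent the wave operator as a singular integral over the rotation group with pseudodifferential coefficients.

## 1. Introduction

Write $x=r\theta$ with $\theta\in\mathbb S=\mathbb S^{d-1}$. Put $\mathbb R^d_*=\mathbb R^d\setminus\{0\}$, $B_R=\{r\le R\}$, $n=d-1$ and $\kappa=(d-2)/2$. Let $\mathcal E$ be the completion of $C_c^\infty(\mathbb R^d_*)$ in the norm $\|\nabla u\|_2+\|u/r\|_2$. For $d\ge3$ this is $\dot H^1$. We assume:

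**(H1)** $A$ and $V$ are real and smooth on $\mathbb R^d_*$, $x\cdot A=0$, and for all $\alpha$
$$|\partial^\alpha A|\le C_\alpha r^{-1-|\alpha|},\qquad |\partial^\alpha V|\le C_\alpha r^{-2-|\alpha|}.$$

**(H2)** Zero energy is regular: $H:\mathcal E\to\mathcal E^*$ is invertible.

Then $H$ is self-adjoint on $\{u\in\mathcal E\cap L^2:Hu\in L^2\}$ (see §2). If $H\ge\delta r^{-2}$ on $C_c^\infty(\mathbb R^d_*)$ for some $\delta>0$, then $H$ is coercive on $\mathcal E$. In that case (H2) holds and our operator is the Friedrichs extension. Set
$$P=\mathbf 1_{(0,\infty)}(H),\qquad W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{it\Delta}.$$
The range of $p$ is governed by the following condition, in which $0\le\sigma\le\kappa$.

**(B$_\sigma$)** For all $R>0$ and all $f$ supported in $B_R$, $\ \|r^\sigma H^{-1}f\|_{L^\infty(B_R)}\le CR^2\|r^\sigma f\|_\infty$.

### Results

**Theorem 1.** Assume (H1) and (H2).

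(a) The operators $W_\pm$ exist and have range $PL^2$.

(b) If (B$_\sigma$) holds, then $W_\pm$ are bounded on $L^p$ for $1<p<d/\sigma$. Condition (B$_\sigma$) always holds with $\sigma=0$ if $d=2$, and with some $\sigma<\kappa$ if $d\ge3$.

(c) If (B$_0$) holds, then
$$\|e^{-itH}P\|_{L^1\to L^\infty}\le C|t|^{-d/2},\qquad t\neq0.\tag{D}$$

**Theorem 2 (scale-invariant potentials).** Let $d\ge2$, $A=\mathbf A(\theta)/r$ and $V=a(\theta)/r^2$, with $\mathbf A,a$ smooth and $\theta\cdot\mathbf A=0$. Suppose the lowest eigenvalue $\lambda_1$ of $(-i\nabla_{\mathbb S}+\mathbf A)^2+a$ exceeds $-\kappa^2$, and put $\nu=\sqrt{\lambda_1+\kappa^2}$. Then $W_\pm$ are unitary. For $1<p<\infty$ they are bounded on $L^p$ if and only if $d/p>\kappa-\nu$. Estimate (D) holds if and only if $\lambda_1\ge0$.

**Theorem 3 (short-range magnetic potentials).** Let $d\ge3$. Let $A,V$ be real and smooth on $\mathbb R^d$, with no gauge condition, and suppose that for some $\varepsilon>0$
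$$|\partial^\alpha A|\le C_\alpha\langle x\rangle^{-1-\varepsilon-|\alpha|},\qquad|\partial^\alpha V|\le C_\alpha\langle x\rangle^{-2-\varepsilon-|\alpha|}.$$
If $Hu=0$ has no nonzero solution in $\dot H^1$, then $W_\pm$ are bounded on $L^p$ for all $1<p<\infty$, and (D) holds.

**Theorem 4 (dispersion is equivalent to heat decay).** Let $d\ge3$. Assume (H1) and $H\ge\delta r^{-2}$ with $\delta>0$. Then (D) holds if and only if $\|e^{-tH}\|_{L^1\to L^\infty}\le Ct^{-d/2}$ for $t>0$. In that case $W_\pm$ are bounded on $L^p$ for all $1<p<\infty$. All these conclusions hold whenever (H1) holds and $V\ge0$.

By intertwining, Theorem 1(b) gives, for every bounded Borel function $F$,
$$\|F(H)P\|_{L^p\to L^q}\approx\|F(-\Delta)\|_{L^p\to L^q},\qquad (d/\sigma)'<p,q<d/\sigma.$$
In this range the uniform resolvent, Bochner–Riesz and wave estimates for $H$ on $PL^2$ are therefore equivalent to the free ones. Since $d/\kappa=2d/(d-2)$, hypotheses (H1) and (H2) alone give all $L^2$-admissible Strichartz estimates for $e^{-itH}P$, including the double endpoint when $d\ge3$.

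### Previous results and what is new

*Wave operators.* For $A=0$ and sufficiently decaying $V$, $L^p$ bounds go back to Yajima [Y]; see [BS] for structure formulas. Miao, Su and Zheng [MSZ] treated $V=c/r^2$ with $c$ constant. Fanelli, Su, Wang, Zhang and Zheng [FSWZZ] proved $L^p$ bounds for intertwiners between planar scale-invariant operators with the same $\mathbf A$. In higher dimensions their result depends on unproved spectral hypotheses, which they conjecture for zonal potentials. D'Ancona, Gao and Zhang [DGZ] bounded $W_\pm$ for planar scale-invariant operators with flux outside $\frac12\mathbb Z$. They also showed that $p=1,\infty$ fail for the Aharonov–Bohm operator.

To my knowledge, in $d\ge3$ no bound for $W_\pm$ with $p\ne2$ was known for a nonzero magnetic field or for nonconstant $a(\theta)$. Composing wave operators in Theorem 2 gives $L^p$-bounded intertwiners between any two of its Hamiltonians. These differ from the eigenfunction-pairing operators of [FSWZZ] and need no hypothesis on eigenvalue clusters.

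*Dispersive estimates.* Fanelli, Felli, Fontelos and Primo [F1, F2] proved (D) for planar scale-invariant operators and for $c/r^2$, $c\ge0$, in $d=3$. They posed the higher-dimensional problem. Taira [T] treated constant $c$ in higher dimensions. Jia and Zhang [JZ1] proved Strichartz estimates, without the double endpoint, in the setting of Theorem 2. Their later work on cones [JZ2] also discusses magnetic potentials, so I claim no priority for (D) in the exactly homogeneous case. For short-range magnetic potentials, Beceanu and Kwon [BK] proved (D) in $d=3$, with $A$ decaying roughly like $r^{-2}$ and with an additional spectral assumption. To my knowledge (D) is new for short-range magnetic potentials in every $d\ge4$, and for the general class (H1).

*Scope.* The decay rates in (H1) are optimal, since Strichartz estimates can fail for slower power decay [GVV, FG]. Some smoothness is necessary in high dimensions [GV], and I do not optimize it. The resonant case $\lambda_1=-\kappa^2$ is not treated. The planar results of [FSWZZ, DGZ] allow that case and finite smoothness.

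### Conventions

Complex conjugation replaces $A$ by $-A$ and exchanges $W_+$ and $W_-$, so we treat only $W_-$.

Let $G=SO(d)$, of dimension $d_G$, with Haar probability measure $dg$. Write $|g|$ for the distance to the identity. For the standard basis $Z_i$ of $\mathfrak{so}(d)$ put
$$\Omega_i=(Z_ix)\cdot\nabla,\qquad X_iF(g)=\partial_sF(ge^{sZ_i})|_{s=0}.$$

For $\gamma=(\lambda,q)\in\mathbb R_+\times G$ define $H_\gamma$ by
$$H[u(\lambda q^{-1}\cdot)]=\lambda^2(H_\gamma u)(\lambda q^{-1}\cdot).$$
These operators satisfy (H1) and (H2) uniformly. A family $u_\gamma$ in a Fréchet space is *tame* if it is smooth in $\gamma$ and bounded with all derivatives in $\log\lambda$ and $q$. Since $x\cdot A=0$,
$$H_\gamma=-\Delta+r^{-2}U,\qquad U=a_0+\sum_ia_i\Omega_i,\qquad|\partial^\alpha a_i|\lesssim r^{-|\alpha|}.\tag{1}$$
The coefficients are tame, and $U=U(r)$ is symmetric on each sphere.

## 2. Outgoing solutions

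Call $u$ *regular* if $\chi u\in\mathcal E$ for all $\chi\in C_c^\infty(\mathbb R^d)$. Take $\chi$ supported in $B_2$ and equal to $1$ on $B_1$. If $u$ is regular, $|z|\le2$ and $(H_\gamma-z)u=F$, then (H2) gives
$$\|\chi u\|_{\mathcal E}\lesssim\|\chi F\|_{\mathcal E^*}+\|u\|_{L^2(B_2)}.\tag{2}$$

Let $u\in\mathcal D=\mathcal E\cap L^2$ and $z=\pm i$. Then $\|u\|_2^2\le|\langle F,u\rangle|$ and $\|\nabla u\|_2^2\lesssim|\langle F,u\rangle|+\|u/r\|_2^2$. With (2) this gives $\|u\|_{\mathcal D}\lesssim\|F\|_{\mathcal D^*}$. The mutually adjoint maps $H\pm i:\mathcal D\to\mathcal D^*$ are therefore invertible. This proves the self-adjointness stated in §1.

The next proof uses a radiation estimate in the style of Ikebe and Saitō [IS].

**Lemma 5.** If $rF\in L^2$, there is a unique $u=\mathcal R_\gamma F\in e^{ir}\mathcal E$ with $(H_\gamma-1)u=F$. Both this $u$ and $u=(H_\gamma-1-i\epsilon)^{-1}F$, $0<\epsilon\le1$, satisfy
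$$\|e^{-ir}u\|_{\mathcal E}\le C\|rF\|_2\tag{3}$$
uniformly in $\gamma$ and $\epsilon$. The latter solutions converge weakly to $\mathcal R_\gamma F$ as $\epsilon\to0$.

*Proof.* It suffices to prove (3) as an a priori estimate for $0\le\epsilon\le1$. The rest then follows by weak compactness.

Write $u=r^{-n/2}e^{ir}c$ and $F=r^{-n/2}e^{ir}f$. In this proof $|\cdot|$ and $(\cdot,\cdot)$ refer to $L^2(\mathbb S)$, and $\|\cdot\|$ to $L^2(dr\,d\theta)$. The left side of (3) is comparable to $\mathcal N=\|c'\|+\|\nabla_\theta c/r\|+\|c/r\|$, and
$$-c''-2ic'-i\epsilon c+r^{-2}Lc=f,\qquad L=-\Delta_{\mathbb S}+\kappa^2-\tfrac14+U(r).\tag{4}$$
Put $\mathcal B=\|rf\|\,\|c/r\|$. For $\epsilon>0$, symmetry gives $\epsilon\|c\|^2\le\mathcal B$.

Pair (4) with $c$, take imaginary parts and integrate over $(0,r)$. This gives $|c|^2+\operatorname{Im}(c',c)\le\mathcal B$, hence
$$|c(r)|^2\le|c'(r)|^2+2\mathcal B.\tag{5}$$
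Next pair (4) with $r(2c'+\epsilon c)$ and take real parts. The terms containing $\operatorname{Im}(c',c)$ cancel, leaving
$$\int\Big[(1+\epsilon r)\big(|c'|^2+r^{-2}(Lc,c)\big)-r^{-1}(L'c,c)\Big]dr=\operatorname{Re}\int r(f,2c'+\epsilon c)\,dr.$$
In both computations the discarded boundary terms are integrable against $dr/r$ near the relevant endpoint, so they vanish along suitable sequences.

Since $U$ and $rL'$ have order one,
$$(Lc,c)\ge\tfrac12|\nabla_\theta c|^2-C|c|^2,\qquad r|(L'c,c)|\le\tfrac14|\nabla_\theta c|^2+C|c|^2.$$
Also $\epsilon\int r^{-1}|c|^2dr\le\mathcal B^{1/2}\|c/r\|$. Therefore $\mathcal N\lesssim\|rf\|+\|c/r\|$.

By (5), $\int_R^\infty r^{-2}|c|^2dr\le R^{-2}\mathcal N^2+2\mathcal B/R$. Near zero use (2) and $\|u\|_{L^2(B_\delta)}\le\delta\mathcal N$. Taking $R$ large and $\delta$ small, we get
$$\mathcal N\lesssim\|rF\|_2+\|u\|_{L^2(\delta\le r\le R)}.\tag{6}$$

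If (3) fails, there are $u_j,\gamma_j,\epsilon_j$ with $\mathcal N_j=1$ and $\|rF_j\|_2\to0$. Along a subsequence the potentials converge in $C^\infty(\mathbb R^d_*)$ to potentials satisfying (H1), and $u_j\rightharpoonup u$ in $e^{ir}\mathcal E$. By (6) and local compactness, $u\ne0$. Since $\epsilon_j\|u_j\|_2^2\to0$, we have $\epsilon_j\to0$. So $(H_\infty-1)u=0$.

Inequality (5) does not use (H2). Applied with $\mathcal B=0$, it gives $u,\nabla u\in L^2$. By the theorem of Ikebe and Uchiyama [IU], such a positive-energy solution vanishes near infinity when the magnetic field and $V$ are $o(1/r)$. Unique continuation gives $u=0$, a contradiction. ∎

### Spherical waves

Let $S^m$ consist of the smooth functions on $\mathbb R^d_*$ with $|\partial^\alpha c|\le C_{\alpha,\delta}r^{m-|\alpha|}$ on $r\ge\delta$, for every $\delta>0$. Put
$$\mathcal O^m_\pm=r^{-n/2}e^{\pm ir}S^m,\qquad\mathcal O^m=\mathcal O^m_++\mathcal O^m_-,\qquad\mathcal O_{\rm out}=\mathcal O^0_++\mathcal O_-^{-1}.$$
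Bounds and convergence in these spaces refer to a choice of amplitudes $c_\pm$. The amplitudes are unique modulo $S^{-\infty}$, as one sees by differentiating a relation $c_+=-e^{-2ir}c_-$. As in (4), $H_\gamma-1$ acts on them by
$$c_\pm\mapsto\mp2ic_\pm'-c_\pm''+r^{-2}Lc_\pm.\tag{7}$$
Hence a solution in $\mathcal O^0$ of $(H_\gamma-1)u=0$, or of the free equation, has $c'_\pm\in S^{-2}$. Thus $c_\pm=c_\pm(\infty,\theta)$ modulo $S^{-1}$. We call $c_-(\infty,\cdot)$ its *incoming data*.

We use two consequences of stationary phase on $\mathbb S$.

**(S1)** If $b\in C^\infty(\mathbb S;S^m)$, then $\int b(x,\omega)e^{ix\cdot\omega}d\omega\in\mathcal O^m$, continuously in $b$. Its amplitudes are $C_\pm b(x,\pm\theta)$ modulo $S^{m-1}$, with constants $C_\pm\ne0$.

**(S2)** Let $\varphi$ equal $1$ near $1$ and $0$ near $-1$. Then
$$\int_G\varphi(\pm\theta\cdot ge_d)e^{ix\cdot ge_d}dg=r^{-n/2}e^{\pm ir}\ell_\pm(r),$$
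where $\ell_\pm\in S^0$ is bounded away from zero for $r\ge R_0$, for some $R_0\geq1$. So on $r\ge R_0$ every element of $\mathcal O^0$ equals $\int_Gb(x,g)e^{ix\cdot ge_d}dg$, with $b=\sum_\pm c_\pm\varphi(\pm\theta\cdot ge_d)/\ell_\pm$.

**Lemma 6.** If $F_\gamma$ is tame in $\mathcal O^{-2}$ and vanishes in a fixed neighbourhood of $0$, then $\mathcal R_\gamma F_\gamma$ is tame in $\mathcal O_{\rm out}$.

*Proof.* By (7), an incoming source with amplitude in $S^{-j-1}$, $j\ge1$, can be solved modulo $S^{-j-2}$ by integrating from infinity. The resulting amplitude lies in $S^{-j}$. Iteration and asymptotic summation give a tame element of $\mathcal O_-^{-1}$, vanishing near $0$, which removes the incoming source up to a rapidly decreasing error. This element lies in $e^{ir}\mathcal E$. By uniqueness in Lemma 5 we may therefore assume $F_\gamma\in\mathcal O_+^{-2}$.

The operator $r^{-2}U$ maps $e^{ir}\mathcal E$ to $r^{-1}L^2$, and
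$$\mathcal R_\gamma-\mathcal R_{\gamma'}=-\mathcal R_\gamma r^{-2}(U_\gamma-U_{\gamma'})\mathcal R_{\gamma'}.$$
So $\mathcal R_\gamma$ is tame as an operator $r^{-1}L^2\to e^{ir}\mathcal E$. Moreover
$$(\mathcal R_{(\lambda,q)}F)\circ g=\mathcal R_{(\lambda,qg)}(F\circ g).$$
Hence all derivatives of $\mathcal R_\gamma F_\gamma$ in $\gamma$ and $\theta$ are bounded in $e^{ir}\mathcal E$. By Sobolev embedding, its amplitude $c$ and all these derivatives are $O(r^{1/2})$.

Now $c''+2ic'=w$, where $w=r^{-2}Lc-f=O(r^{-3/2})$. Since $c'\in L^2$,
$$c'(r)=-\int_0^\infty e^{2is}w(r+s)\,ds.$$
Suppose $\partial_r^jc=O(r^{1/2-j})$ for $j\le J$, with all $\theta$ and $\gamma$ derivatives. Then $\partial_r^Jw=O(r^{-3/2-J})$, and the formula gives the bound for $j=J+1$. So $c\in S^{1/2}$. Finally $2ic'=w-c''\in S^{-3/2}$, so $c\in S^0$. ∎

## 3. From stationary solutions to the wave operator

Let $K=\mathbf 1_{B_R}H^{-1}\mathbf 1_{B_R}$. By (H2), $\|K\|_{L^2\to L^2}\lesssim R^2$. Let $\chi_R=\chi_1(\cdot/R)$ be a smooth cutoff supported in $B_R$ and equal to $1$ on $B_{R/2}$. If $u$ is a regular solution of $(H-\lambda^2)u=0$ and $\lambda R$ is small, then
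$$\chi_Ru=H^{-1}\big(\lambda^2\chi_Ru+[H,\chi_R]u\big)=(1-\lambda^2K)^{-1}K[H,\chi_R]u.\tag{8}$$

A *packet* is a family of regular solutions of $(H-\lambda^2)u_\lambda=0$ such that $\lambda\mapsto u_\lambda(\cdot/\lambda)\in\mathcal O^0$ is smooth and compactly supported in $(0,\infty)$. By (S1), there is a unique $f$ with $\hat f\in C_c^\infty(\mathbb R^d_*)$ such that
$$f_\lambda(x)=(2\pi)^{-d/2}\lambda^n\int_{\mathbb S}e^{i\lambda x\cdot\omega}\hat f(\lambda\omega)\,d\omega$$
has, after the same rescaling, the same incoming data as $u_\lambda$.

**Lemma 7.** For a packet and this $f$, $\ \lim_{t\to-\infty}e^{itH}e^{it\Delta}f=\int u_\lambda\,d\lambda$ in $L^2$.

*Proof.* Put $u(t)=\int e^{-it\lambda^2}u_\lambda\,d\lambda$. By (8), $\chi_Ru_\lambda$ is continuous in $\mathcal E$ for small $R$. Integration by parts in $\lambda$ shows that $u(t)$ and its derivatives decrease rapidly as $r\to\infty$. Thus $u(t)$ lies in the domain of $H$ and solves $i\partial_tu=Hu$ in $L^2$. So $u(t)=e^{-itH}u(0)$.

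Since the incoming data agree,
$$u_\lambda-f_\lambda=\mathbf 1_{r\ge1}\,r^{-n/2}e^{i\lambda r}a(\lambda,\theta)+w_\lambda,$$
with $a$ smooth and compactly supported and $w_\lambda$ bounded in $L^2$. Integrate against $e^{-it\lambda^2}d\lambda$ with $t<0$. The first term gives $O(r^{-n/2}(r+|t|)^{-1})$, which tends to $0$ in $L^2$. The second tends to $0$ by the Riemann–Lebesgue lemma. Hence $\|u(t)-e^{it\Delta}f\|_2\to0$. ∎

## 4. Beams

We split the plane wave $e^{ix_d}$ dyadically in the impact parameter. After rescaling, each piece is a semiclassical beam that avoids the origin. The essential point is to construct it uniformly along the entire line.

Write $x=(y,\tau)\in\mathbb R^n\times\mathbb R$ and $D=-i\nabla_y$. Let $\mathcal Y^m$ be the space of functions satisfying
$$|\partial_\tau^j\partial_y^\alpha v|\le C_{j\alpha N}\langle\tau\rangle^{m-j}\langle y\rangle^{-N}\quad\text{for all }j,\alpha,N.$$
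It is invariant under the Fourier transform in $y$. Fix:

- a real radial $\Phi\in C_c^\infty(\mathbb R^n)$ equal to $\sqrt{1-|\zeta|^2}$ for $|\zeta|\le1/2$;
- $\rho\in C_c^\infty(|\zeta|<1/4)$ equal to $1$ near $0$, and $\rho_1\in C_c^\infty(|\zeta|<1/2)$ equal to $1$ for $|\zeta|\le1/3$;
- a symbol $\chi$ of order zero, supported in $\{r\ge1/8,\ |y|\le8\langle\tau\rangle\}$ and equal to $1$ on $\{r\ge1/4,\ |y|\le4\langle\tau\rangle\}$;
- a partition of unity $1=\sum_{k\ge0}\beta_k(y)$, with $\beta_0\in C_c^\infty$ and $\beta_k=\beta(2^{-k}\cdot)$ for $k\ge1$, where $\beta\in C_c^\infty(1/2<|y|<2)$.

Put $E_h=e^{i\tau\Phi(hD)/h}$.

**(S3)** The operator $E_1\rho_1(D)$ maps $\mathcal Y^m$ continuously to $\mathcal O^m$. If $v\in\mathcal Y^0$ satisfies the $\mathcal Y^{-1}$ bounds for $\tau\le0$, its image lies in $\mathcal O_{\rm out}$.

Indeed, $|\nabla\Phi|\le1/\sqrt3$ on $\operatorname{supp}\rho_1$, so the image decreases rapidly in $|y|\ge|\tau|$. In $|y|\le2|\tau|$ the amplitude $\rho_1(\zeta)\hat v(\zeta,\tau)$ is a symbol in $x$. There (S1) applies with $\omega=(\zeta,\Phi(\zeta))$, which lies in the upper hemisphere.

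**Lemma 8.** Let $a$ be a symbol of order $m$ on $\mathbb R^d$ supported in $|y|\le8\langle\tau\rangle$. Then
$$a^\sharp(h)=E_h^{-1}aE_h:\mathcal Y^{m'}\to\mathcal Y^{m+m'}$$
extends smoothly to $h\in[0,1]$, with bounds controlled by seminorms of $a$. Its Taylor coefficients at $h=0$ are differential operators, and $a^\sharp(0)=a$.

*Proof.* The function $a(\langle\tau\rangle y,\tau)$ lies in $\mathcal Y^m$. Hence $a=\int\check a(\eta,\tau)e^{iy\cdot\eta/\langle\tau\rangle}d\eta$ with $\check a\in\mathcal Y^m$. It follows that
$$\widehat{a^\sharp v}(\zeta,\tau)=\int\check a(\eta,\tau)\,e^{i\Theta}\,\hat v\Big(\zeta-\frac\eta{\langle\tau\rangle},\tau\Big)d\eta,\tag{9}$$
where
$$\Theta=-\frac\tau{\langle\tau\rangle}\int_0^1\eta\cdot\nabla\Phi\Big(h\zeta-\frac{sh\eta}{\langle\tau\rangle}\Big)ds.$$
Every derivative of $\Theta$ under $\partial_h,\partial_\zeta,\langle\tau\rangle\partial_\tau$ is bounded by a polynomial in $(\zeta,\eta)$, uniformly in $h$ and $\tau$. The rapid decay of $\check a$ and $\hat v$ gives the mapping property. At $h=0$ we have $\Theta=0$, and the Taylor coefficients of $e^{i\Theta}$ are polynomials in $(\zeta,\eta)$. ∎

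**Proposition 9.** For $k\ge0$ and $h=2^{-k}$ there are $v_k$, tame in $\mathcal Y^0$ uniformly in $k$, with the following properties.

1. $v_0=\beta_0$. For $k\ge1$, $v_k$ is supported in $y\in\operatorname{supp}\beta$, $\partial_\tau v_k\in\mathcal Y^{-2}$, and $v_k\to\beta$ as $\tau\to-\infty$.
2. Put $u_k(x)=[\chi E_h\rho(hD)v_k](hx)$ and $F_k=(H_\gamma-1)u_k$. For every $N$, the family $2^{kN}F_k$ is tame in $\mathcal O^{-2}$, uniformly in $k$.

*Proof.* The case $k=0$ follows from (1) and (S3). For $k\ge1$ we rescale by $h$ and work with $\tilde H=H_{(h\lambda,q)}$ at energy $h^{-2}$. Its coefficients are tame uniformly in $k$. In taking Taylor expansions we hold these coefficients fixed and treat the remaining $h$ as an independent variable.

*Conjugation.* Rotations in $y$ commute with $E_h$. Write $\Phi_j=\partial_j\Phi$. Then
$$E_h^{-1}y_jE_h=y_j-\tau\Phi_j(hD),\qquad E_h^{-1}\partial_\tau E_h=\partial_\tau+ih^{-1}\Phi(hD).$$
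Since $\Phi\Phi_j=-\zeta_j$ near $\operatorname{supp}\rho$, on the range of $\rho(hD)$ we have
$$hE_h^{-1}(y_j\partial_\tau-\tau\partial_j)E_h=y_j\big(h\partial_\tau+i\Phi(hD)\big)-h\Phi_j(hD)\,\tau\partial_\tau,$$
$$hE_h^{-1}(-\Delta-h^{-2})E_h=-\big(h\partial_\tau+2i\Phi(hD)\big)\partial_\tau.$$
In the first formula the terms growing in $\tau$ have cancelled, so its right side preserves $\mathcal Y^m$. Apply Lemma 8 to $\chi$ and to $\chi r^{-2}a_i$. This gives
$$h\chi(\tilde H-h^{-2})E_h\rho(hD)v=E_he,\qquad e=\mathsf M(h)\partial_\tau v+\mathsf N(h)v.$$
Here $\mathsf M:\mathcal Y^m\to\mathcal Y^m$ and $\mathsf N:\mathcal Y^m\to\mathcal Y^{m-2}$ are smooth in $h\in[0,1]$. Their Taylor coefficients $\mathsf M_l,\mathsf N_l$ are differential operators. Moreover $\mathsf M_0=-2i\chi$, and $\mathsf N_0$ is multiplication by a symbol of order $-2$.

*Transport equations.* On $y\in\operatorname{supp}\beta$ we have $\chi=1$. Solve successively
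$$-2i\partial_\tau w_j+\mathsf N_0w_j=-\sum_{l=1}^j(\mathsf M_l\partial_\tau+\mathsf N_l)w_{j-l},\qquad w_j|_{\tau=-\infty}=\delta_{j0}\beta.$$
The coefficient $\mathsf N_0$ and the right side have order $-2$ in $\tau$, so they are integrable. By induction, $w_j\in\mathcal Y^0$ and $\partial_\tau w_j\in\mathcal Y^{-2}$ are tame and supported in $y\in\operatorname{supp}\beta$. Let $v=v_k$ be a Borel sum of $\sum h^jw_j$, with the leading term uncut. Then $e=O(h^\infty)$ in $\mathcal Y^{-2}$, with all $\gamma$ derivatives.

*Errors.* We have
$$(\tilde H-h^{-2})\chi E_h\rho(hD)v=h^{-1}E_h\rho_1(hD)e+h^{-1}E_h(1-\rho_1(hD))e+[\tilde H,\chi]E_h\rho(hD)v.$$

The function $e$ is a finite sum of terms $a^\sharp\tilde v$, with $\tilde v$ bounded in $\mathcal Y^0$ and of frequency $|h\zeta|\le1/4$. In (9), an output frequency $|h\zeta|\ge1/3$ forces $|\eta|\ge\langle\tau\rangle/(12h)$. Hence $(1-\rho_1(hD))e$ is $O(h^\infty)$ in the Schwartz space $\mathscr S(\mathbb R^d)$. The same holds after applying $E_h$, which loses only powers of $h$ there.

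For the commutator, the kernel of $E_h\rho(hD)$ has phase $((y-y')\cdot\zeta+\tau\Phi(\zeta))/h$. If $x\in\operatorname{supp}(1-\chi)$ and $y'\in\operatorname{supp}\beta$, then $|y-y'+\tau\nabla\Phi|\gtrsim\langle x\rangle$. Integration by parts gives
$$(1-\chi)E_h\rho(hD)v,\quad[\tilde H,\chi]E_h\rho(hD)v=O(h^\infty)\quad\text{in }\mathscr S(\mathbb R^d).\tag{10}$$

Undoing the scaling costs only a power of $h$ in each seminorm. It turns $E_h\rho_1(hD)$ into $E_1\rho_1(D)$, to which (S3) applies. ∎

## 5. The structure formula

Put $m_k(g)=2^{kd_G}(1+2^k|g|)^{-N}$. A sequence $(b_k)_{k\ge0}$ of smooth functions of $(x,\xi,g)$, vanishing for $|x||\xi|<1/8$, is *admissible* if for all $j,\alpha,\alpha',N$, uniformly in $k$,
$$|\nabla_g^j\partial_x^\alpha\partial_\xi^{\alpha'}b_k|\lesssim2^{kj}|x|^{-|\alpha|}|\xi|^{-|\alpha'|}m_k(g).\tag{11}$$
It is *cancellative* if, for some admissible sequences $(b_k^i)$,
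$$b_k=2^{-k}\Big(b_k^0+\sum_{i\ge1}X_ib_k^i\Big).\tag{12}$$
Define
$$I[b](x,\xi)=\int_Gb(x,\xi,g)e^{ix\cdot g\xi}dg.$$

**Theorem 10.** Assume (H1) and (H2). Then $W_-$ exists, and for $\hat f\in C_c^\infty(\mathbb R^d_*)$
$$W_-f(x)=(2\pi)^{-d/2}\int\psi(x,\xi)\hat f(\xi)\,d\xi,\qquad\psi=\psi_{\rm low}+\sum_{k\ge0}I[b_k].$$
Here $(b_k)$ is cancellative, $b_k$ vanishes for $|x||\xi|<2^k/8$, and $\psi_{\rm low}$ is supported in $|x||\xi|\le C$. Under (B$_\sigma$),
$$|\partial_\xi^\alpha\psi_{\rm low}|\lesssim(|x||\xi|)^{-\sigma}|\xi|^{-|\alpha|}.\tag{13}$$

*Proof.* *Step 1: definition of $\psi$.* Set
$$\psi_\gamma=\sum_ku_k-\mathcal R_\gamma\sum_kF_k.$$
The sums are locally finite, and $\psi_\gamma$ is a regular solution of $(H_\gamma-1)\psi_\gamma=0$. For $\xi=\lambda\omega$, let $\psi(x,\xi)$ be the average of $\psi_{(\lambda,q)}(\lambda q^{-1}x)$ over $\{q:qe_d=\omega\}$. It is a regular solution of $(H-|\xi|^2)\psi=0$.

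*Step 2: the terms $k\ge1$.* Up to a constant factor,
$$u_k(x)=\chi(hx)\int e^{ix\cdot(\zeta,\Phi(\zeta))}\rho(\zeta)\,h^{-n}\hat v_k(\zeta/h,h\tau)\,d\zeta.$$
On $\operatorname{supp}\chi(h\cdot)$ we have $\langle h\tau\rangle\approx h|x|$. So each $x$ derivative of the amplitude gains $|x|^{-1}$.

Choose a smooth $s(\zeta)\in G$ with $s(0)=1$ and $s(\zeta)e_d=(\zeta,\Phi(\zeta))$. Use coordinates $g=s(\zeta)g_0$, with $g_0$ in the stabilizer of $e_d$. Insert a smooth probability density in $g_0$, concentrated at scale $h$ about the identity. We obtain
$$u_k=\int_G\tilde b_k(x,g;\gamma)e^{ix\cdot ge_d}dg,$$
where $\tilde b_k$ and its $\gamma$ derivatives satisfy the bounds (11) in $x$ and $g$.

Since $v_k$ vanishes near $y=0$, we can write $v_k=\sum_jy_j(y_jv_k/|y|^2)$. Thus $\hat v_k(\zeta/h,\cdot)$ is $h$ times a $\zeta$-divergence of functions of the same kind. Each $\partial_{\zeta_j}$ is a smooth combination of the $X_i$, so $\tilde b_k$ has the form (12).

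Let $b_k(x,\xi,g)$ be the average of $\tilde b_k(\lambda q^{-1}x,q^{-1}gq;\gamma)$ over $qe_d=\omega$. The contribution of $u_k$ to $\psi$ is then $I[b_k]$. Differentiating $q^{-1}gq$ in $q$ produces a vector field vanishing at $g=1$. This costs a factor $O(2^k|g|)$, which the decay of $m_k$ absorbs. Conjugation also preserves the span of the $X_i$. Hence (11) and (12) hold.

*Step 3: the remaining term.* By Lemma 6, $u_0-\mathcal R_\gamma\sum F_k$ is tame in $\mathcal O^0$. Split it with a radial cutoff into parts supported in $r\ge R_0$ and in $r\le2R_0$. By (S2) the first gives $I[b_0]$; condition (12) imposes nothing for $k=0$. The second defines $\psi_{\rm low}$.

Tameness gives (13) on $|x||\xi|\ge\delta$, for any $\delta>0$. For small $|x||\xi|$ we have $\psi_{\rm low}=\psi$. Let $|\xi|\approx\lambda_0$ and apply (8) with $R=\delta/\lambda_0$ and $\delta$ small. The source $[H,\chi_R]\psi$ is supported in $r\approx R$, and its $\partial_\xi^\alpha$ derivative is $O(R^{-2}\lambda_0^{-|\alpha|})$. By (B$_\sigma$), $K$ has norm $O(R^2)$ on $r^{-\sigma}L^\infty(B_R)$. The Neumann series in (8) therefore converges in that space with all $\xi$ derivatives. This proves (13).

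*Step 4: identification.* We claim that
$$u_\lambda=(2\pi)^{-d/2}\lambda^n\int_{\mathbb S}\psi(\cdot,\lambda\omega)\hat f(\lambda\omega)\,d\omega$$
is a packet with the same incoming data as $f_\lambda$. After the substitution $x\to x/\lambda$, the $k$th term is a multiple of
$$\int_{\mathbb S}e^{ix\cdot\omega}\Big[\int_Gb_k(x/\lambda,\lambda g^{-1}\omega,g)\,\hat f(\lambda g^{-1}\omega)\,dg\Big]d\omega.$$
By (12) and integration by parts, the bracket is $O(2^{-k})$ in $C^\infty(\mathbb S;S^0)$, with all $\lambda$ derivatives. By (S1) the series converges in $\mathcal O^0$. So $u_\lambda$ is a packet.

Define $u_k^{\rm free}$ as $u_k$, but with $\beta$ in place of $v_k$ for $k\ge1$. The same convergence holds for these free beams. Since $\sum_kE_1\rho(D)\beta_k=e^{i\tau}$, estimate (10) shows that $\sum_ku_k^{\rm free}-e^{i\tau}$ is a Schwartz function. By (S3), each $u_k-u_k^{\rm free}$ lies in $\mathcal O_{\rm out}$, and by Lemma 6 so does $\mathcal R_\gamma\sum F_k$.

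Thus the incoming amplitude of $u_\lambda-f_\lambda$ is a uniformly convergent series of functions tending to $0$ at infinity. This proves the claim. Lemma 7 and density finish the proof. ∎

*Proof of Theorem 1(a).* By intertwining, $\operatorname{Ran}W_-\subset PL^2$. Conversely, let $F\in C_c^\infty(\mathbb R^d_*)$ and $\varphi\in C_c^\infty(0,\infty)$. Stone's formula and Lemma 5 give
$$\varphi(H)F=\frac1{\pi i}\int\lambda\varphi(\lambda^2)\big[(H-\lambda^2-i0)^{-1}-(H-\lambda^2+i0)^{-1}\big]F\,d\lambda.$$
By Lemma 6 and its complex conjugate, the integrand is a packet. So $\varphi(H)F\in\operatorname{Ran}W_-$ by Lemma 7. Such vectors span a dense subspace of $PL^2$, and $\operatorname{Ran}W_-$ is closed. ∎

## 6. The $L^p$ bound

By (13) and dyadic decomposition in $\xi$, the operator defined by $\psi_{\rm low}$ has kernel
$$O\big(|x|^{-\sigma}(|x|+|x'|)^{\sigma-d}\big).$$
This majorant is homogeneous of degree $-d$. By Schur's test it is bounded on $L^p$ if $\int(1+|x'|)^{\sigma-d}|x'|^{-d/p}dx'<\infty$, that is, if $1<p<d/\sigma$.

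Put $\operatorname{Op}(b)f=\int I[b]\hat f\,d\xi$. We show that the partial sums of $\sum_k\operatorname{Op}(b_k)$ are uniformly bounded on $L^p$ for every $1<p<\infty$. The scheme is that of Duoandikoetxea and Rubio de Francia [DR], applied to angular frequency.

Fix $N$ large. Integrating over the stabilizer of $\theta$ shows that the image of $m_k\,dg$ under $g\mapsto g^{\pm1}\theta$ has density
$$\lesssim2^{kn}(1+2^k|\theta'-\theta|)^{-n-1}.\tag{14}$$

**Lemma 11.** If $(b_k)$ is admissible and $1<p<\infty$, then
$$\|(\operatorname{Op}(b_k)f_k)_k\|_{L^p(\ell^2)}\lesssim\|(f_k)_k\|_{L^p(\ell^2)}.$$

*Proof.* Let $T_gf=f(g^{-1}\cdot)$. Then $\operatorname{Op}(b_k)=\int C_{k,g}T_g\,m_k(g)\,dg$, where, up to a constant, $C_{k,g}$ has symbol $b_k(x,g^{-1}\xi,g)/m_k(g)$.

The $C_{k,g}$ are Calderón–Zygmund operators with uniform constants. The standard kernel bounds follow from (11), because $|x|^{-1}\lesssim|\xi|$ on the support. For the $L^2$ bound, the parts with $|x|\approx|x'|\approx2^j$ are dilates of a bounded family of $S^0_{1,0}$ operators. The rest has kernel $O((|x|+|x'|)^{-d})$, which is bounded on $L^2$ by Schur's test.

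Apply Cauchy–Schwarz in $g$, and then Calderón–Zygmund theory with values in the Hilbert space $\bigoplus_kL^2(m_k\,dg)$. This gives
$$\|(\operatorname{Op}(b_k)f_k)_k\|^2_{L^p(\ell^2)}\lesssim\Big\|\sum_k\int|T_gf_k|^2m_k\,dg\Big\|_{p/2}.$$
For $p\ge2$, pair the right side with $w\in L^{(p/2)'}$. By (14), $\sup_k\int|T_g^{-1}w|m_k\,dg$ is dominated by the Hardy–Littlewood maximal function of $w$ on each sphere. This proves the lemma for $p\ge2$.

The adjoints $\int(T_g^{-1}C_{k,g}^*T_g)T_g^{-1}m_k\,dg$ have the same form, so duality gives $p<2$. ∎

Since $X_ie^{ix\cdot g\xi}=\Omega_i^\xi e^{ix\cdot g\xi}$, integration by parts gives
$$\Omega_i^\xi I[b]=I[\Omega_i^\xi b-X_ib],\qquad\operatorname{Op}(b)\Omega_i=\operatorname{Op}(X_ib-\Omega_i^\xi b).\tag{15}$$
Also $T_q^{-1}\operatorname{Op}(b)T_q=\operatorname{Op}(b(qx,q\xi,qgq^{-1}))$. Differentiating in $q$ shows that commutation with $\Omega_i$ preserves admissibility. With $\Omega_0=1$, we conclude:

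1. If $(b_k)$ is admissible, then $2^{-k}\operatorname{Op}(b_k)\Omega_i$ and $2^{-k}\Omega_i\operatorname{Op}(b_k)$ come from admissible sequences.
2. If $(b_k)$ is cancellative, then $\operatorname{Op}(b_k)=2^{-k}\sum_{i\ge0}\operatorname{Op}(\tilde b_k^i)\Omega_i$ with $(\tilde b^i_k)$ admissible. There is also such a representation with the $\Omega_i$ on the left.

Let $J=(1-\Delta_{\mathbb S})^{1/2}$, and recall that $\Delta_{\mathbb S}=\sum_{i\ge1}\Omega_i^2$. The operators $\Omega_iJ^{-1}$ commute with $J$. They have order zero on $\mathbb S$, so they are bounded on $L^p$. For every $\varphi\in C_c^\infty(0,\infty)$, the Littlewood–Paley inequality on $\mathbb S$, a consequence of [S, Theorem 5.3.1], gives
$$\|(\varphi(2^{-j}J)f)_j\|_{L^p(\ell^2)}\lesssim\|f\|_p.$$

Choose $Q_j=\varphi(2^{-j}J)$ with $\sum_{j\ge0}Q_j=1$ and $Q_j=0$ for $j<0$. For $j\ge0$, insert $J^2J^{-2}$ and use property 1 twice. For $j<0$, use property 2. In both cases $\operatorname{Op}(b_k)Q_{k+j}$ is a finite sum of terms
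$$O(2^{-|j|})\operatorname{Op}(\tilde b_k)\,\tilde\varphi(2^{-k-j}J)\,Y.$$
Here $(\tilde b_k)$ is admissible, $\tilde\varphi\in C_c^\infty(0,\infty)$, and $Y\in\{1,\Omega_iJ^{-1}\}$, all independent of $j$. The analogous statement holds for $Q_{k+l}\operatorname{Op}(b_k)$.

Use whichever of these two representations gives the larger gain. Cauchy–Schwarz in $k$ and Lemma 11 then yield
$$\Big|\sum_k\langle\operatorname{Op}(b_k)Q_{k+j}f,Q_{k+l}w\rangle\Big|\lesssim2^{-\max(|j|,|l|)}\|f\|_p\|w\|_{p'}.$$
Summing over $j,l\in\mathbb Z$ proves the bound in Theorem 1(b). ∎

## 7. The dispersive estimate

Assume (B$_0$). Absorb $\psi_{\rm low}$ into $I[b_0]$ by adding $\psi_{\rm low}e^{-ix\cdot g\xi}$ to $b_0$. By (13), the estimates (11) with $\alpha=0$ persist. This section uses neither $x$ derivatives nor the support condition on $b_0$.

We have $e^{-itH}P=W_-e^{it\Delta}W_-^*$. Insert a smooth radial cutoff $\varphi(\xi/M)$, with $M\to\infty$ at the end. The bounds (11) are invariant under $(x,\xi)\mapsto(sx,\xi/s)$, and $t<0$ follows from $t>0$ by taking adjoints. So it suffices to prove $\sum_{k,l}|\mathcal I_{kl}|\lesssim1$, uniformly in $x,x',M$, where
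$$\mathcal I_{kl}=\int e^{-i|\xi|^2}\varphi(\xi/M)\,I[b_k](x,\xi)\,\overline{I[b_l](x',\xi)}\,d\xi.$$
By symmetry assume $k\le l$.

*The $\xi$ integral.* If $m$ has bounded support and $|\partial^\alpha m|\lesssim|\xi|^{-|\alpha|}$, then
$$\int e^{-i|\xi|^2+iw\cdot\xi}m(\xi)\,d\xi=e^{i|w|^2/4}a_1(w)+a_2(w),\tag{16}$$
where $a_1,a_2$ depend linearly on $m$ and
$$|a_1|\lesssim1,\qquad|\nabla a_1|+|a_2|+|\nabla a_2|\lesssim\langle w\rangle^{-1}.$$
To see this, split $m$ smoothly at $|\xi|\approx1$. The inner part gives $a_2$ after one integration by parts, since $d\ge2$. The outer part $m^{\rm out}$ gives $a_1(w)=\int e^{-i|\eta|^2}m^{\rm out}(w/2+\eta)\,d\eta$. This is a symbol of order zero, by repeated integration by parts in $\eta$.

Apply (16) with $w=g^{-1}x-g'^{-1}x'$ and $m=\varphi(\xi/M)b_k(x,\xi,g)\overline{b_l(x',\xi,g')}$. We get
$$\mathcal I_{kl}=\iint\big(e^{i\phi}a_1+a_2\big)\,dg\,dg',\qquad\phi=|w|^2/4.$$
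The bounds for $a_1,a_2$ now carry the factor $m_k(g)m_l(g')$. A $g$ derivative falling on $m$ costs $2^k$. In particular $|\mathcal I_{kl}|\lesssim1$ for any sequences obeying (11).

*Decay in $l-k$.* Apply (12) to $b_l$ and use (15). Then integrate $\Omega_i^\xi$ by parts. It annihilates the radial factor and costs $2^k$ on $I[b_k]$. Hence
$$|\mathcal I_{kl}|\lesssim2^{k-l}.\tag{17}$$

*Geometry.* Put $z=|x||x'|$ and $s=1+\sqrt z$. Let $\vartheta$ be the sine of the angle between $g^{-1}x$ and $g'^{-1}x'$. Let $\vartheta_0$ be its value at $g=g'=1$, and put $\mu=s+z\vartheta_0$. Then
$$|\nabla_g\phi|\approx z\vartheta,\quad|\nabla_g^2\phi|\lesssim z,\quad|w|\ge\sqrt z\,\vartheta,\quad|\nabla_gw|\lesssim s\langle w\rangle,\quad|\vartheta-\vartheta_0|\lesssim|g|+|g'|.$$
For the first bound, the $X_i\phi$ are, up to sign, the components of $\frac12g^{-1}x\wedge g'^{-1}x'$. For the fourth, $|\nabla_gw|\lesssim|x|$. If $|x|\le2|x'|$ then $|x|\le\sqrt{2z}$, and otherwise $|x|\le2|w|$.

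*Cancellation.* Apply (12) to $b_k$ and move $X_i$ onto $e^{iw\cdot\xi}$. By (16) this produces a factor $2^{-k}(s+z\vartheta)$. Its integral against $m_km_l$ is $O(2^{-k}(\mu+z2^{-k}))$. Thus
$$|\mathcal I_{kl}|\lesssim2^{-k}\mu\qquad\text{if }2^k\ge s.\tag{18}$$

*Oscillation.* Put $\Lambda=2^k+s$. The operator
$$(\Lambda^2+|\nabla_g\phi|^2)^{-1}(\Lambda^2-i\nabla_g\phi\cdot\nabla_g)$$
fixes $e^{i\phi}$. A total $g$ derivative of $a_1$ costs $O(\Lambda)$, and $|\nabla_g^2\phi|\lesssim\Lambda^2$. So one integration by parts gains the factor $\Lambda/(\Lambda+z\vartheta)$. The same factor bounds $a_2$, because $\langle w\rangle^{-1}\lesssim s/(s+z\vartheta)$. Therefore
$$|\mathcal I_{kl}|\lesssim\iint\frac{m_k(g)\,m_l(g')}{1+z\vartheta/\Lambda}\,dg\,dg'.$$

If $2^k\ge s$, then $z/\Lambda\le2^k\le2^l$, and so
$$(1+z\vartheta/\Lambda)^{-1}\lesssim(1+z\vartheta_0/\Lambda)^{-1}(1+2^k|g|+2^l|g'|).$$
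This gives $|\mathcal I_{kl}|\lesssim2^k/\mu$.

If $2^k<s$, then $(1+z\vartheta/\Lambda)^{-1}\lesssim(s\vartheta)^{-1/2}$. By (14), $\int\vartheta^{-1/2}m_k\,dg\lesssim2^{k/2}$. This gives $|\mathcal I_{kl}|\lesssim(2^k/s)^{1/2}$.

*Summation.* Together with (18), we have shown $|\mathcal I_{kl}|\lesssim\epsilon_k$, where
$$\epsilon_k=\begin{cases}(2^k/s)^{1/2},&2^k<s,\\ \min(2^k/\mu,\ \mu/2^k),&2^k\ge s.\end{cases}$$
Taking the geometric mean with (17),
$$\sum_{k\le l}|\mathcal I_{kl}|\lesssim\sum_{k\le l}2^{(k-l)/2}\epsilon_k^{1/2}\lesssim1.$$
This proves Theorem 1(c). ∎

## 8. Verification of the zero-energy conditions

The next lemma also completes the proof of Theorem 1(b).

**Lemma 12.** Assume (H1) and (H2), and let $0\le s\le\kappa$. Then (B$_{\kappa-s}$) holds if $s$ is small enough. It also holds if $H\ge\nu^2r^{-2}$ and $s<\nu$.

*Proof.* Let $\varpi=\min(M,\max(r^{-s},M^{-1}))$, so that $|\nabla\log\varpi|\le s/r$. Then $\varpi H\varpi^{-1}-H=O(s)$ as a map $\mathcal E\to\mathcal E^*$, and
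$$\operatorname{Re}\langle\varpi H\varpi^{-1}v,v\rangle\ge\langle Hv,v\rangle-s^2\|v/r\|_2^2.$$
Under either hypothesis, $u=H^{-1}f$ therefore satisfies $\|\varpi u/r\|_2\lesssim\|r\varpi f\|_2$, uniformly in $M$. Let $M\to\infty$ and put $\sigma=\kappa-s$. For $f$ supported in $B_R$ we get
$$\|r^{\sigma-d/2}u\|_2\lesssim R^2\|r^\sigma f\|_\infty.$$
The interior elliptic $L^\infty$ estimate on dyadic annuli, which is uniform by (H1), gives (B$_\sigma$). ∎

**Proof of Theorem 2.** The radial Hardy inequality gives $H\ge\nu^2r^{-2}$. So (H2) holds and $P=1$. Lemma 12 gives (B$_0$) if $\lambda_1>0$. If $\lambda_1<0$, it gives (B$_\sigma$) for all $\sigma\in(\kappa-\nu,\kappa]$.

If $\lambda_1=0$, then $d\ge3$. Let $\Pi$ be the projection onto the kernel of the angular operator. It has a smooth integral kernel and commutes with $H$ and with radial weights. On $\operatorname{Ran}(1-\Pi)$ we have $H\ge\tilde\nu^2r^{-2}$ with $\tilde\nu>\kappa$, so the proof of Lemma 12 applies with $s=\kappa$. On $\operatorname{Ran}\Pi$ the operator acts as the free radial Laplacian, for which the Newton potential gives the required bound. Thus (B$_0$) holds.

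Theorem 1 now gives all the positive assertions.

Suppose $\nu<\kappa$, and let $\phi_1$ be an angular ground state. For $0\le\eta\in C_c^\infty(0,\infty)$ with $\eta\ne0$, the family
$$u_\lambda=\eta(\lambda)r^{-\kappa}J_\nu(\lambda r)\phi_1(\theta)$$
is a packet. By Lemma 7, $u=\int u_\lambda d\lambda$ equals $W_-f$ for a Schwartz function $f$. Near the origin $|u|\approx r^{\nu-\kappa}|\phi_1|$. So $u\notin L^p$ when $d/p\le\kappa-\nu$. Also $u\in L^1\cap L^2$, while $e^{-itH}u$ has the same singularity for small $t$. So (D) fails. ∎

**Proof of Theorem 3.** Put $\phi(r\theta)=\int_r^\infty\theta\cdot A(s\theta)\,ds$. The operator $H'=e^{-i\phi}He^{i\phi}$ has vector potential $A+\nabla\phi$ and satisfies (H1). Multiplication by $e^{i\phi}$ preserves $\mathcal E$ and every $L^p$. Since $\phi\to0$ at infinity, $W_\pm(H)=e^{i\phi}W_\pm(H')$. It therefore suffices to verify (H2) and (B$_0$) in the original gauge.

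The perturbation $Q=H+\Delta$ is compact from $\dot H^1$ to $\dot H^{-1}$. The Fredholm alternative gives (H2).

Let $\mathcal X_m\subset C^1(\mathbb R^d_*)$ be the space with norm $\sup\langle r\rangle^m(|u|+r|\nabla u|)$. For $u\in\mathcal X_m$, $m\ge0$, we have $|Qu|\lesssim r^{-1}\langle r\rangle^{-1-\varepsilon-m}$. The Newton kernel shows that $T=(-\Delta)^{-1}Q$ maps $\mathcal X_m$ to $\mathcal X_{m'}$ whenever $m'\le m+\varepsilon$ and $m'<d-2$. It also gives $|\nabla Tu|\lesssim1+|\log r|$ near $0$. With interior regularity and Arzelà–Ascoli, these bounds make $T$ compact on $\mathcal X_0$.

Let $f$ be bounded and supported in $B_R$. Then $u_0=(-\Delta)^{-1}f$ lies in $\mathcal X_{d-2}$, and $\|u_0\|_{\mathcal X_0}\lesssim R^2\|f\|_\infty$. By iteration, any solution $u\in\mathcal X_0$ of $(1+T)u=u_0$ lies in $\mathcal X_m$ for all $m<d-2$. Hence $u\in\mathcal E$ and $u=H^{-1}f$.

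Taking $f=0$ shows that $1+T$ is injective on $\mathcal X_0$, and therefore invertible. So $\|H^{-1}f\|_\infty\lesssim R^2\|f\|_\infty$, which is (B$_0$). ∎

**Proof of Theorem 4.** Here $P=1$. Conjugation by bounded Lipschitz weights, as in Lemma 12, gives the Davies–Gaffney estimate
$$\|\mathbf 1_Ee^{-tH}\mathbf 1_{E'}\|_{L^2\to L^2}\le e^{-\operatorname{dist}(E,E')^2/4t}.$$
By Coulhon and Sikora [CS], this estimate and the bound $\|e^{-tH}\|_{L^1\to L^\infty}\lesssim t^{-d/2}$ imply
$$|e^{-tH}(x,x')|\lesssim t^{-d/2}e^{-c|x-x'|^2/t}.$$
Integrating in $t$ gives $|(H+\epsilon)^{-1}f|\lesssim(-\Delta)^{-1}|f|$, uniformly in $\epsilon>0$. By coercivity, $(H+\epsilon)^{-1}f\rightharpoonup H^{-1}f$ in $\mathcal E$ for bounded, compactly supported $f$. So (B$_0$) holds, and Theorem 1 applies.

Conversely, assume (D). Choose $\varphi\in\mathscr S(\mathbb R)$ equal to $e^{-\lambda}$ for $\lambda\ge0$. Adjust it on the negative axis so that its moments of order at most $d$ vanish. Then $e^{-tH}=c\int\hat\varphi(s)e^{istH}ds$ and $\int|\hat\varphi(s)||s|^{-d/2}ds<\infty$. This gives the heat bound.

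Finally, if $V\ge0$, then $H\ge\kappa^2r^{-2}$ by the radial Hardy inequality. The diamagnetic inequality $|e^{-tH}f|\le e^{t\Delta}|f|$ gives the heat bound. ∎
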